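\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\LL{\mathcal{L}}
\def\BB{\mathcal{B}}
\def\nn{\mathfrak{n}}
\def\la{\lessapprox}
\def\dv{\operatorname{div}}
\def\Op{\operatorname{Op}}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Wave turbulence for Euler--Maxwell]{Wave turbulence for the Euler--Maxwell system in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that random solutions of the Euler--Maxwell system for electrons on a large torus, with amplitude $\eps$ and large total energy, stay smooth up to time $\eps^{-2+\delta}$ for any $\delta>0$, and that their spectrum moves at the rate predicted by the three-wave kinetic equation. The kinetic time is $\eps^{-2}$. The system is quasilinear and has no dissipation or forcing. The proof uses Gaussian functional inequalities in place of diagrammatic expansions.
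\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

This paper is about the long time behavior of a plasma filled with weak random waves. The model is the Euler--Maxwell system for electrons in three dimensions, which in the units of \cite{IoPa} reads
\begin{equation}\label{EM}
\begin{split}
&\partial_tn+\dv((1+n)v)=0,\\
&\partial_tv+v\cdot\nabla v+c_1^2\nabla n+E+v\times B=0,\\
&\partial_tB+\nabla\times E=0,\\
&\partial_tE-c_2^2\nabla\times B=(1+n)v.
\end{split}
\end{equation}
Here $c_1$ is the thermal speed, $c_2$ is the speed of light, and $0<c_1<c_2$. We impose Gauss's law and the irrotationality condition,
\begin{equation}\label{constr}
n=-\dv E,\qquad B=\nabla\times v,
\end{equation}
both of which are preserved by the evolution.

The linearized system carries Langmuir waves and light waves. These solve Klein--Gordon equations with different speeds, and they have large sets of quadratic resonances. Ionescu and Pausader \cite{IoPa} proved that small localized solutions are nevertheless global: localized waves disperse before the resonances can transfer much energy. Waves that fill the whole plasma cannot disperse. According to the theory of weak turbulence \cite{SaGa,ZLF}, the resonances then govern the evolution, and the spectrum of a random wave field of amplitude $\eps$ solves a kinetic equation on the time scale $\eps^{-2}$. Our goal is to construct solutions of \eqref{EM} in this regime, up to an arbitrarily small power of the kinetic time, and to verify the kinetic prediction on that interval.

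\subsection{Statement of the results}

We work on $\T=\R^3/L\mathbb{Z}^3$, with frequencies in $\mathbb{Z}_L^3=(2\pi/L)\mathbb{Z}^3$. Let
\begin{equation*}
\Lambda_j(k):=(1+c_j^2|k|^2)^{1/2},\qquad j=1,2.
\end{equation*}
A \emph{mode} is a pair $\alpha=(k_\alpha,s)$ with $s\in\{1,2,3\}$. For each $k$ we fix an orthonormal basis $e_{(k,1)},e_{(k,2)},e_{(k,3)}$ of $\R^3$, with $e_{(k,1)}=k/|k|$ if $k\neq0$. The modes $(k,1)$, $k\neq 0$, have type $1$ (Langmuir waves), and the others have type $2$ (light waves). Given two functions $\phi=(\phi_1,\phi_2)$ on $\R^3$, we write $\phi_\alpha=\phi_j(k_\alpha)$, where $j$ is the type of $\alpha$. Let $\omega_\alpha:=\Lambda_\alpha$ and
\begin{equation*}
(\mathbf v_\alpha,\mathbf E_\alpha):=
\begin{cases}
\big((\omega_\alpha/2)^{1/2}e_\alpha,\,(2\omega_\alpha)^{-1/2}e_\alpha\big)&\text{ for type }1,\\
\big((2\omega_\alpha)^{-1/2}e_\alpha,\,(\omega_\alpha/2)^{1/2}e_\alpha\big)&\text{ for type }2.
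\end{cases}
\end{equation*}
A state satisfying \eqref{constr} is described by complex amplitudes $a_\alpha$, through
\begin{equation}\label{ampl}
v=2L^{-3/2}\,\Re\sum_\alpha a_\alpha\mathbf v_\alpha e^{ik_\alpha\cdot x},\qquad E=2L^{-3/2}\,\Re\sum_\alpha ia_\alpha\mathbf E_\alpha e^{ik_\alpha\cdot x}.
\end{equation}
The linear evolution is $a_\alpha(t)=e^{-it\omega_\alpha}a_\alpha(0)$. We consider the initial data
\begin{equation}\label{data}
a_\alpha(0)=\eps\,\nn_\alpha^{1/2}g_\alpha,
\end{equation}
where the $g_\alpha$ are independent standard complex Gaussians. These data have typical size $\eps$ at each point, and total energy of order $\eps^2L^3$. We say that an event holds \emph{with overwhelming probability} if, for every $M$, its complement has probability at most $C_M\eps^M$.

\begin{theorem}\label{MainThm1}
Assume that $0<c_1<c_2$, $\delta\in(0,1)$, $K\geq2$, and that $\nn_1,\nn_2:\R^3\to[0,\infty)$ are even, continuous and compactly supported. Let $\eps$ be sufficiently small and
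\begin{equation*}
\eps^{-2}\leq L\leq\eps^{-K},\qquad T:=\eps^{-2+\delta}.
\end{equation*}
Then, with overwhelming probability, the system \eqref{EM}--\eqref{constr} with data \eqref{data} has a unique smooth solution on $[0,T]\times\T$. Moreover, for all $t\in[0,T]$,
\begin{equation}\label{concl1}
\|(n,v,E,B)(t)\|_{W^{4,\infty}}\leq\eps^{1-\delta},
\end{equation}
\begin{equation}\label{concl2}
\Big(L^{-3}\sum_\alpha\omega_\alpha|a_\alpha(t)-e^{-it\omega_\alpha}a_\alpha(0)|^2\Big)^{1/2}\leq\eps^{2-\delta/5}(1+t)^{1/2}.
\end{equation}
\end{theorem}

Our second result concerns the spectrum. With $\nu_\alpha:=k_\alpha\cdot\mathbf E_\alpha$, the interaction coefficients are
\begin{equation}\label{Vdef}
V_{\alpha\beta\gamma}:=\nu_\alpha\,\mathbf v_\beta\cdot\mathbf v_\gamma+\nu_\beta\,\mathbf v_\gamma\cdot\mathbf v_\alpha+\nu_\gamma\,\mathbf v_\alpha\cdot\mathbf v_\beta.
\end{equation}
In weak form, the three-wave kinetic equation is $\partial_\tau\sum_s\int\phi_{(k,s)}\nn_{(k,s)}\,dk=\mathcal K(\nn;\phi)$, where $\tau=\eps^2t$ and
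\begin{equation}\label{WKE}
\begin{split}
\mathcal K(\nn;\phi):=\frac{1}{8\pi^2}\sum_{s,s',s''}\iint &V_{\alpha\beta\gamma}^2\,\boldsymbol\delta(\omega_\alpha-\omega_\beta-\omega_\gamma)\,(\phi_\alpha-\phi_\beta-\phi_\gamma)\\
&\times(\nn_\beta\nn_\gamma-\nn_\alpha\nn_\beta-\nn_\alpha\nn_\gamma)\,dk'dk''.
\end{split}
\end{equation}
Here $\alpha=(k'+k'',s)$, $\beta=(k',s')$, $\gamma=(k'',s'')$. The Dirac measure $\boldsymbol\delta$ is well defined by Lemma \ref{manifold}.

\begin{theorem}\label{MainThm2}
Under the hypotheses of Theorem \ref{MainThm1}, let $\phi_1,\phi_2\in C_c^\infty(\R^3\setminus\{0\})$ be real and even, and let
\begin{equation*}
N_\phi(t):=\frac{(2\pi)^3}{\eps^2L^3}\sum_\alpha\phi_\alpha|a_\alpha(t)|^2.
\end{equation*}
For any $\varsigma>0$ there is a constant $C_\varsigma$ such that, for $\eps$ sufficiently small and with overwhelming probability,
\begin{equation}\label{concl3}
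\big|N_\phi(t)-N_\phi(0)-\eps^2t\,\mathcal K(\nn;\phi)\big|\leq\eps^2(\varsigma t+C_\varsigma)\qquad\text{ for all }t\in[0,T].
\end{equation}
\end{theorem}

\begin{remark}
(i) The law \eqref{concl3} holds for individual solutions, and not only in the mean.

(ii) Two processes contribute to \eqref{WKE}: a light wave decays either into a light wave and a Langmuir wave (Raman scattering), or into two Langmuir waves. If $\nn_1=0$, $\nn_2>0$ on a large ball, $\phi_2=0$, and $\phi_1\geq0$ is positive on a large annulus, then $\mathcal K(\nn;\phi)>0$. Thus the factor $\eps^2t^{1/2}$ in \eqref{concl2} is sharp, up to the small power of $\eps$.

(iii) We do not reach the kinetic time itself. Since $\eps^2T=\eps^\delta$, Theorem \ref{MainThm2} identifies the collision operator, but it does not follow the kinetic equation until the spectrum has changed by an amount of order one.
\end{remark}

\subsection{Comments and plan of the proof}\label{comments}

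\subsubsection{Previous results.} Klein--Gordon systems with different speeds were studied by Germain \cite{Ge}, and the system \eqref{EM} by Germain--Masmoudi \cite{GeMa}. Ionescu--Pausader \cite{IoPa} obtained global solutions of \eqref{EM} for all values of the speeds, and Deng \cite{De} removed the non-degeneracy conditions that \cite{IoPa} imposes on general systems. The two-fluid model and the two-dimensional problem are treated in \cite{GuIoPa} and \cite{DeIoPa}. For a single Klein--Gordon equation the localization of the data is not needed, see Hou--Yin \cite{HoYi}. All of these results require the total energy to be small, whereas here it is at least of order $\eps^{-4}$. Even if one knew \eqref{concl1}, the standard energy inequality would only be useful up to time about $\eps^{-1}$, and the resonances prevent the usual improvement by a normal form \cite{Sh}.

Kinetic equations have been derived for semilinear dispersive equations. For the cubic Schr\"odinger equation, see Buckmaster--Germain--Hani--Shatah \cite{BGHS}, then Collot--Germain \cite{CoGe} and Deng--Hani \cite{DeHa1}, who came within a small power of the kinetic time, and Deng--Hani \cite{DeHa2}, who reached it. Quadratic models are treated by Ampatzoglou--Collot--Germain \cite{ACG}, by Ma \cite{Ma} in the presence of viscosity, and by Staffilani--Tran \cite{StTr} in the presence of noise. These proofs expand the solution in Feynman diagrams, and for a quasilinear equation each order of the expansion loses a derivative. The closest quasilinear result that we know is due to Deng--Ionescu--Pusateri \cite{DIP1,DIP2}. They construct random gravity water waves with large energy, on a time interval that is shorter than the kinetic time by a fixed power of $\eps$. To our knowledge, Theorems \ref{MainThm1} and \ref{MainThm2} are the first results that come within an arbitrarily small power of the kinetic time for a quasilinear system without dissipation or noise.

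\subsubsection{General strategy.} We do not expand the solution in order to construct it. Write the system as $\partial_tZ=\LL Z+Q(Z,Z)$, and consider the operators
\begin{equation}\label{heur}
X_I=\int_Ie^{-s\LL}Q(Z(s),\cdot\,)e^{s\LL}\,ds,
\end{equation}
suitably truncated in frequency. The trivial bound for $X_I$ is $\eps|I|$, and for random waves one expects $\eps|I|^{1/2}$. The proof is a bootstrap between two statements.

(I) If $Z$ has small amplitude and $X_I$ satisfies the square root bound, then $Z$ stays smooth, and the flow linearized at $Z$ is bounded on $L^2$ almost up to time $\eps^{-2}$. This step is deterministic.

(II) The linearized flow is the derivative of the solution with respect to the Gaussian data. Once it is bounded, Pisier's inequality \cite{Pi} compares $X_I$, which depends on the data in a complicated way, with a Gaussian random matrix. The norm of that matrix is controlled by a count of three-wave resonances.

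The use of functional inequalities as a substitute for expansions is familiar from stochastic homogenization \cite{GlOt}. Gaussian matrix inequalities were applied to operators like \eqref{heur} by Black--Drogin--Hern\'andez \cite{BDH}, for the linear Schr\"odinger equation with a given Gaussian potential. We pass from $X_I$ to the flow by Young's integration argument \cite{Yo}, in the spirit of Chouk--Gubinelli \cite{ChGu}. The new point is that these tools close on the nonlinear solution itself, and can be combined with quasilinear energy estimates.

\subsubsection{High frequencies.} The quasilinear terms act only on Langmuir waves. Since $c_1<c_2$, a high frequency Langmuir wave does not resonate with any low frequency wave, and we decouple it by a good unknown and a bounded normal form, as in \cite{AlDe,DeIoPa}. High frequency light waves do resonate with low frequency waves, but these interactions gain a derivative, a feature of the system already exploited in \cite{GeMa,DeIoPa}. They are included in the operators $X_I$.
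\medskip

Section \ref{MainSec} states the two main propositions and deduces the theorems from them. Sections \ref{DetProof} and \ref{ProbProof} carry out steps (I) and (II). Section \ref{technical} contains the auxiliary inequalities and the analysis of the phases.

\section{Reductions and proofs of the main theorems}\label{MainSec}

\subsection{Local existence results}

By a \emph{solution} we mean a smooth solution of \eqref{EM}--\eqref{constr} with $1+n>0$. The system is symmetric hyperbolic and preserves \eqref{constr}, see \cite[Section 2]{IoPa}. We use the following consequences of the standard theory \cite{Ka}. Smooth data with $1+n>0$ have a unique maximal solution, which continues as long as its $H^4$ norm is bounded and $n\geq-1/2$. In a smooth finite dimensional family of data, existence on $[0,t]$ is an open condition, and the solution depends smoothly on the parameters.

Let $\Pi_1(\xi)$ be the orthogonal projection onto $\R\xi$, let $\Pi_2=1-\Pi_1$, and define the Fourier multipliers
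\begin{equation*}
P_1:=\Lambda_1^2\Pi_1+\Pi_2,\qquad P_2:=\Pi_1+\Lambda_2^2\Pi_2,\qquad\Lambda:=\Lambda_1\Pi_1+\Lambda_2\Pi_2.
\end{equation*}
Since $P_1=1-c_1^2\nabla\dv$, $P_2=1+c_2^2\operatorname{curl}^2$ and $\Lambda=(P_1P_2)^{1/2}$, their symbols and the powers of their symbols are smooth on $\R^3$. Using \eqref{constr}, the system becomes
\begin{equation*}
\partial_tv=-P_1E-\tfrac12\nabla|v|^2,\qquad\partial_tE=P_2v+nv.
\end{equation*}
The $\R^6$-valued function $Z:=(P_2^{1/2}v,P_1^{1/2}E)$ therefore solves
\begin{equation}\label{maineq}
\partial_tZ=\LL Z+Q(Z,Z),\qquad\LL:=\begin{pmatrix}0&-\Lambda\\ \Lambda&0\end{pmatrix},\qquad Q(Z,Z):=\begin{pmatrix}-\frac12\nabla|v|^2\\ P_1^{1/2}(nv)\end{pmatrix},
\end{equation}
where $Q$ is a symmetric bilinear map. The fields $n,v,E,B$ are obtained from $Z$ by smooth multipliers of order at most $0$, and $\|Z\|_{H^N}\approx\|(n,v,E,B)\|_{H^N}$. The group $e^{t\LL}$ is unitary on $L^2$. For $\sigma=(j,\pm)$, let $\Pi_\sigma(\xi)$ be the projection onto the vectors $(z,\pm iz)$ with $z=\Pi_j(\xi)z$, and let $\omega_\sigma:=\pm\Lambda_j$. Then $\LL=-i\sum_\sigma\omega_\sigma\Pi_\sigma$.

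In terms of the amplitudes \eqref{ampl}, $\|Z\|_{L^2}^2=2\sum\omega_\alpha|a_\alpha|^2$, and \eqref{maineq} is the Hamiltonian system $i\dot a_\alpha=\partial H/\partial\overline{a_\alpha}$ with $H=\sum\omega_\alpha|a_\alpha|^2+H_3$ and
\begin{equation}\label{H3}
H_3=\frac12\int_\T n|v|^2\,dx=\frac{1}{6L^{3/2}}\sum V_{\alpha_1\alpha_2\alpha_3}\,a_{\alpha_1}^{\iota_1}a_{\alpha_2}^{\iota_2}a_{\alpha_3}^{\iota_3}.
\end{equation}
Here $a^+=a$, $a^-=\overline a$, and the sum is over modes and signs with $\sum_j\iota_jk_{\alpha_j}=0$.

\subsection{Definitions, function spaces, and the main propositions}

Let
\begin{equation}\label{param}
\eps_1:=\eps^{1-\delta/10},\qquad\lambda:=\eps^{-\kappa},\qquad\text{ so that }\quad\eps_1T^{1/2}=\eps^{2\delta/5}.
\end{equation}
Constants in $\lesssim$ are independent of $\eps$, $L$ and $t$. We write $X\la Y$ if $X\lesssim\lambda^AY$, where the exponent $A$ is an \emph{absolute} constant. In particular $\log(1/\eps)\la1$. We fix $\kappa>0$ so small that each of the finitely many factors $\lambda^A$ below is at most $\eps^{-\delta/100}$. Then we fix an integer $N_0$, sufficiently large in terms of $\kappa$ and $K$. Let $k_0$ be the absolute integer in Lemma \ref{calculus}, and let $k_1=k_0+10$.

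Let $\psi:\R^3\to[0,1]$ be smooth and radial, equal to $0$ for $|\xi|\leq1$ and to $1$ for $|\xi|\geq2$. Let $\chi_\lambda(\xi):=1-\psi(\xi/\lambda)$ and $P:=\chi_\lambda(D)$. We normalize $\widehat f(\xi)=L^{-3/2}\int_\T fe^{-ix\cdot\xi}dx$. Norms without a subscript are $L^2$ norms, or operator norms on $L^2$.

We consider symbols $m(\eta,\xi)[z]$, which are $6\times6$ matrices depending linearly on $z\in\mathbb C^6$, and the associated operators
\begin{equation*}
\widehat{\BB_m(Y)W}(\zeta):=L^{-3/2}\sum_{\eta+\xi=\zeta}m(\eta,\xi)[\widehat Y(\eta)]\,\widehat W(\xi).
\end{equation*}
We write $m\in\mathcal M^r$ if
\begin{equation*}
|\partial_\eta^a\partial_\xi^bm(\eta,\xi)|\lesssim_{a,b}(\lambda\langle\eta\rangle)^{A(a,b)}\langle\xi\rangle^{r-|b|}
\end{equation*}
for all multi-indices $a,b$, with absolute exponents $A(a,b)$. We use the same notation for scalar and matrix symbols. For example, $Q(Y,W)=\BB_q(Y)W$ with $q\in\mathcal M^1$.

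\begin{definition}\label{MainDef}
A symbol $m\in\mathcal M^0$ is admissible if it is supported in $\{|\eta|\leq2\lambda,\ |\xi|\leq2/\eps\}$. For such $m$ and an interval $I$ let
\begin{equation*}
X_I^m(Y):=\int_Ie^{-s\LL}\,\BB_m(Y(s))\,e^{s\LL}\,ds.
\end{equation*}
Given a finite family $\mathcal F$ of admissible symbols, closed under $m(\eta,\xi)\mapsto m(-\eta,-\xi)$, let
\begin{equation*}
\|Y\|_{S_t}:=\max\Big\{\sup_{s\in[0,t]}\|PY(s)\|_{L^\infty},\ \max_{m\in\mathcal F}\,\sup_{I\subseteq[0,t]}|I|^{-1/2}\|X_I^m(Y)\|\Big\}.
\end{equation*}
\end{definition}

Fix a ball containing the supports of $\nn_1,\nn_2$, and let $\mathcal H\subseteq L^2(\T:\R^6)$ be the space of real functions with frequencies in this ball. The data \eqref{data} can be written as
\begin{equation}\label{data2}
Z(0)=\eps\,\mathfrak a(D)g,\qquad\mathfrak a:=\sum_{j=1}^2(\Lambda_j\nn_j)^{1/2}\Pi_j,
\end{equation}
where $g$ is a standard Gaussian vector in $\mathcal H$. Let $R:=8(\dim\mathcal H)^{1/2}\approx L^{3/2}$.

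The first proposition is deterministic.

\begin{proposition}\label{Det}
There are two admissible symbols such that, if $\mathcal F$ contains them, the following holds. Assume that $\|g\|\leq R$, and that $Z$ is a solution on $[0,t]$, $t\leq T$, with data \eqref{data2} and $\|Z\|_{S_t}\leq\eps_1$.

(i) For $s\in[0,t]$ we have $\|Z(s)\|_{H^{N_0}}\leq2\|Z(0)\|_{H^{N_0}}\lesssim\eps L^{3/2}$, and
\begin{equation}\label{small}
\|Z(s)\|_{W^{k_1,\infty}}\la\eps_1,\qquad\|Z(s)-PZ(s)\|_{H^{k_1+2}}\leq\eps^{10}.
\end{equation}

(ii) Let $P_*$ be the projection onto frequencies $|\xi|\leq2\lambda$. Any smooth solution of $\partial_sW=\LL W+2Q(Z,W)$ satisfies, for $s,s'\in[0,t]$,
\begin{equation}\label{lin}
\begin{split}
&\|W(s)\|\leq2\|W(0)\|,\\
&\big\|P_*\big(e^{-s\LL}W(s)-e^{-s'\LL}W(s')\big)\big\|\la\eps_1|s-s'|^{1/2}\|W(0)\|.
\end{split}
\end{equation}
\end{proposition}

From now on $\mathcal F$ contains these two symbols. For $t\in[0,T]$ and $g\in\mathcal H$ we define
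\begin{equation*}
\mathcal S_t(g):=\min\big\{1,\ \max(\|g\|/R,\ \eps_1^{-1}\|Z\|_{S_t})\big\}
\end{equation*}
if the solution with data \eqref{data2} exists on $[0,t]$, and $\mathcal S_t(g):=1$ otherwise. The second proposition closes the bootstrap.

\begin{proposition}\label{Prob}
(i) The function $\mathcal S_t$ is Lipschitz on $\mathcal H$, with constant $\la\eps/\eps_1$.

(ii) With overwhelming probability, $\mathcal S_T\leq1/4$ and $\|e^{s\LL}Z(0)\|_{S_T}\leq\eps_1/4$.
\end{proposition}

We fix a smooth function $\theta$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,1]$. We also fix a \emph{grid} of equally spaced times in $[0,T]$, containing $0$ and $T$, with step $h\approx\eps^{4K}$, and an $h$-net in $\T$. Their cardinalities are bounded by a fixed power of $1/\eps$. We now show that the two propositions imply the theorems.

\subsection{Proof of Theorem \ref{MainThm1}}\label{Thm1proof}

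Assume that the event in Proposition \ref{Prob} (ii) holds. Then the solution exists on $[0,T]$, and \eqref{concl1} follows from \eqref{small}.

To prove \eqref{concl2}, let $f(s):=e^{-s\LL}Z(s)$, $f_1:=Z(0)$, and
\begin{equation*}
Q_s(u,u'):=e^{-s\LL}Q(Pe^{s\LL}u,Pe^{s\LL}u').
\end{equation*}
By \eqref{small}, $\partial_sf=Q_s(f,f)+e$ with $\|e(s)\|\lesssim\eps^{10}$. We include the admissible symbol $\chi_\lambda(\eta)\chi_\lambda(\xi)q$ in $\mathcal F$. Fix $t\in(0,T]$, and let
\begin{equation*}
\mu:=\eps L^{3/2},\qquad\beta:=\eps_1(1+t)^{1/2},\qquad\tri{u}:=\|u(0)\|+t^{1/2}\sup_{s,s'\in[0,t]}\frac{\|u(s)-u(s')\|}{|s-s'|^{1/2}}.
\end{equation*}
Lemma \ref{Young} and the bounds on the $S_T$ norms give
\begin{equation}\label{Yng}
\tri{\textstyle\int_0^{\,\cdot}Q_s(F,u)\,ds}\la\beta\tri{u}\qquad\text{ for }F\in\{f,f_1\}.
\end{equation}
Since $\beta\lesssim\eps^{2\delta/5}$, it follows first that $\tri f\lesssim\mu$, and then that
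\begin{equation}\label{r1}
\tri{f-f_1}\la\beta\mu.
\end{equation}
This implies \eqref{concl2}.

\subsection{Proof of Theorem \ref{MainThm2}}

Let $\Gamma:=\sum_j(2\Lambda_j)^{-1}\phi_j\Pi_j$. This multiplier is smooth, has compact support, and commutes with $\LL$. Since $\phi$ is even,
\begin{equation*}
N_\phi(t)=(2\pi)^3\mu^{-2}\langle\Gamma f(t),f(t)\rangle.
\end{equation*}
We add to $\mathcal F$ the admissible symbol $q^\dagger$ defined by $\langle Q(Pu,Pu'),\Gamma Y\rangle=\langle\BB_{q^\dagger}(Y)u,u'\rangle$ for real $u,u',Y$.

\medskip
\textbf{Step 1: expansion to second order.} We continue with the event and the notation of subsection \ref{Thm1proof}. Let
\begin{equation*}
f_2:=\int_0^{\,\cdot}Q_s(f_1,f_1)\,ds,\qquad f_3:=2\int_0^{\,\cdot}Q_s(f_1,f_2)\,ds,
\end{equation*}
and $r_1:=f-f_1$, $r_2:=r_1-f_2$, $r_3:=r_2-f_3$. Then
\begin{equation*}
\partial_sr_2=Q_s(f+f_1,r_1)+e,\qquad\partial_sr_3=2Q_s(f_1,r_2)+Q_s(r_1,r_1)+e.
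\end{equation*}
By \eqref{Yng} and \eqref{r1}, $\tri{f_2}\la\beta\mu$ and $\tri{r_2}\la\beta^2\mu$. The first term of $\partial_sr_3$ therefore contributes $\la\beta^3\mu$ to $\|r_3(t)\|$. For the second term we write
\begin{equation*}
\int_0^t\langle Q_s(r_1,r_1),\Gamma f_1\rangle\,ds=\int_0^t\big\langle e^{-s\LL}\BB_{q^\dagger}(e^{s\LL}f_1)e^{s\LL}r_1,r_1\big\rangle\,ds.
\end{equation*}
We apply Lemma \ref{Young} to the function $r_1\otimes r_1$, with values in the trace class operators, and bound this by $\la\beta\tri{r_1}^2$. Thus $|\langle r_3(t),\Gamma f_1\rangle|\la\beta^3\mu^2$, and
\begin{equation}\label{expansion}
|N_\phi(t)-N_\phi(0)-p_3(t)-p_4(t)|\la\beta^3,
\end{equation}
where
\begin{equation*}
p_3:=2(2\pi)^3\mu^{-2}\langle\Gamma f_1,f_2\rangle,\qquad p_4:=(2\pi)^3\mu^{-2}\big(2\langle\Gamma f_1,f_3\rangle+\langle\Gamma f_2,f_2\rangle\big).
\end{equation*}
Notice that $\beta^3\lesssim\eps^{\delta/5}\eps^2(1+t)$. Since the data have bounded frequencies, the cutoffs $P$ play no role in $f_2$ and $f_3$. Hence $p_3$ and $p_4$ are the terms of degrees $3$ and $4$ in the Taylor expansion of $N_\phi(t)$ with respect to the data.

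\medskip
\textbf{Step 2: the mean of $p_4$.} Clearly $\E p_3=0$. To compute $\E p_4$ we pass to the variables $e^{is\omega_\alpha}a_\alpha$, still denoted $a_\alpha$. Their Hamiltonian $H_3(s)$ is obtained by multiplying each monomial $M=\prod_ja_{\alpha_j}^{\iota_j}$ in \eqref{H3} by $e^{-is\Omega}$, where $\Omega=\sum_j\iota_j\omega_{\alpha_j}$. Let $\phi_M:=\sum_j\iota_j\phi_{\alpha_j}$. Then
\begin{equation*}
\frac{d}{ds}\sum_\alpha\phi_\alpha|a_\alpha|^2=\frac{i}{6L^{3/2}}\sum V\phi_Me^{-is\Omega}M,\qquad
\frac{dM}{ds}=-i\sum_{j=1}^3\iota_j\frac{\partial H_3(s)}{\partial a_{\alpha_j}^{-\iota_j}}\prod_{l\neq j}a_{\alpha_l}^{\iota_l}.
\end{equation*}
We evaluate the last expression on the data and apply Wick's formula. A pairing of the two factors in $\prod_{l\neq j}$ with each other forces $k_{\alpha_j}=0$ and $\phi_M=0$, so it does not contribute. The two remaining pairings give
\begin{equation*}
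-i\eps^4L^{-3/2}Ve^{is\Omega}\,\nn_M,\qquad\nn_M:=\sum_{j=1}^3\iota_j\prod_{l\neq j}\nn_{\alpha_l}.
\end{equation*}
Integrating twice in time and symmetrizing under $\iota\to-\iota$, we obtain
\begin{equation*}
\E p_4(t)=\frac{(2\pi)^3\eps^2}{6L^6}\sum V^2\phi_M\nn_M\,\frac{1-\cos(t\Omega)}{\Omega^2}.
\end{equation*}
All frequencies in this sum are bounded. The two sign patterns with $\iota_1=\iota_2=\iota_3$ have $|\Omega|\geq3$ and contribute $O(\eps^2)$. The other six patterns contribute equally. After summing over the polarizations of each type, $V^2\phi_M\nn_M$ is bounded, compactly supported, and continuous where the three frequencies are nonzero. Since $t/L\leq\eps^\delta$, Lemma \ref{manifold} shows that $\E p_4(t)/(\eps^2t)\to\mathcal K(\nn;\phi)$ as $t\to\infty$ and $\eps\to0$. For bounded $t$ we have $\E p_4(t)=O(\eps^2)$. Therefore
\begin{equation}\label{mean}
|\E p_4(t)-\eps^2t\,\mathcal K(\nn;\phi)|\leq\tfrac12\eps^2(\varsigma t+C_\varsigma).
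\end{equation}

\medskip
\textbf{Step 3: concentration.} Let $F:=\theta(\mathcal S_T)\,[N_\phi(t)-N_\phi(0)]$, extended by $0$ where $\mathcal S_T=1$. Where $\mathcal S_T<1$, Proposition \ref{Det} gives $|N_\phi|\lesssim1$ and $|\nabla_gN_\phi|\lesssim\mu^{-2}\cdot\mu\cdot\eps=L^{-3/2}\leq\eps^3$. By Proposition \ref{Prob} (i),
\begin{equation*}
|\nabla_gF|\lesssim\eps^3+\mathbf 1_{\{\mathcal S_T>1/4\}}.
\end{equation*}
Using \eqref{Pisier} and Proposition \ref{Prob} (ii), $(\E|F-\E F|^p)^{1/p}\lesssim_p\eps^3$ for every $p$. So, with overwhelming probability, $|F-\E F|\leq\eps^{5/2}$ at all grid times.

The second moments of $p_3$ and $p_4$ are bounded by a fixed power of $1/\eps$. We may thus take expectations in \eqref{expansion}, which gives $|\E F-\E p_4(t)|\la\beta^3$. Together with \eqref{mean} this proves \eqref{concl3} at the grid times, with room to spare. Since $|\partial_tN_\phi|\la\eps_1$, it holds at all times.

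\section{Proof of Proposition \ref{Det}}\label{DetProof}

\subsection{Reduction to a linear estimate}

Fix a smooth function $\vartheta:\R\to[0,1]$ with $\vartheta(y)+\vartheta(-y)=1$ and $\vartheta(y)=1$ for $y\leq-1$. Let
\begin{equation*}
b_0:=2q,\qquad b_1:=2\,\vartheta\Big(\log\frac{\langle\eta\rangle}{\langle\xi\rangle}\Big)\frac{\langle\xi+\eta\rangle^{N_0}}{\langle\xi\rangle^{N_0}}\,q.
\end{equation*}
The linearized equation is \eqref{lineq} below with $b=b_0$. By the symmetry of $Q$, the function $\langle D\rangle^{N_0}Z$ solves \eqref{lineq} with $b=b_1$. On the support of $b_1$ we have $\langle\eta\rangle\lesssim\langle\xi\rangle$. Therefore $b_1$ is $2q$ times a scalar symbol in $1+\mathcal M^{-1}$, with exponents that do not depend on $N_0$.

\begin{lemma}\label{LinLemma}
For $b\in\{b_0,b_1\}$ there is an admissible symbol $m$ with the following property. If $Z$ is a solution on $[0,t]$, $t\leq T$, that satisfies \eqref{small} and $\|X_I^m(Z)\|\leq\eps_1|I|^{1/2}$ for all $I\subseteq[0,t]$, then \eqref{lin} holds for any smooth solution of
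\begin{equation}\label{lineq}
\partial_sW=\LL W+\BB_b(Z)W.
\end{equation}
\end{lemma}

The proposition follows from this lemma. Indeed, suppose that $\|Z\|_{H^{N_0}}\leq4\|Z(0)\|_{H^{N_0}}$ on $[0,t']$. Then
\begin{equation*}
\|Z-PZ\|_{H^{k_1+2}}\lesssim\lambda^{k_1+2-N_0}\eps L^{3/2}\ll\eps^{10}
\end{equation*}
by the choice of $N_0$. The first bound in \eqref{small} follows from $\|PZ\|_{L^\infty}\leq\eps_1$ and the inequalities of Bernstein and Sobolev. The lemma with $b=b_1$ improves the constant $4$ to $2$, and (i) follows by continuity. Part (ii) is the lemma with $b=b_0$.

\subsection{Proof of Lemma \ref{LinLemma}}

Let $\rho:=C_0\lambda$, with $C_0$ as in Lemma \ref{nonres}. In this proof an \emph{error} is an operator of norm $\la\eps_1^2$ on $L^2$. We use Lemma \ref{calculus} throughout. A symbol of order $1$ supported in $|\xi|\leq8\rho$ has order $0$ at the cost of a factor $\lambda$, so it suffices to compute principal symbols for $|\xi|\geq8\rho$.

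\medskip
\textbf{Step 1: the good unknown.} If $W$ corresponds to $(n',v')$, then
\begin{equation}\label{2Q}
2Q(Z,W)=\big(-\nabla(v\cdot v'),\ P_1^{1/2}(nv'+n'v)\big).
\end{equation}
Modulo lower order terms, $P_1^{1/2}$ is $\Lambda_1\Pi_1$ and $P_2^{-1/2}$ is $\Pi_1$. Hence the principal symbol of $\BB_b(Z)$ is
\begin{equation*}
\mathsf B=-i(v\cdot\xi)\Pi_1+n\begin{pmatrix}0&0\\ \Lambda_1\Pi_1&0\end{pmatrix}.
\end{equation*}
Let $\gamma:=\sqrt{1+n}-1$, $\Psi:=\psi(D/4\rho)\Pi_1(D)$, and
\begin{equation*}
\begin{split}
G&:=1+\gamma\,\psi(D/\rho)\begin{pmatrix}\Pi_1(D)&0\\0&0\end{pmatrix},\\
\mathcal A&:=\Psi\big[-v\cdot\nabla-\tfrac12\dv v+\tfrac12(\gamma\LL+\LL\gamma)\big]\Psi.
\end{split}
\end{equation*}
The operator $\mathcal A$ is skew-adjoint, with principal symbol $\mathsf A=(-iv\cdot\xi+\gamma\LL(\xi))\Pi_1$. If $\mathsf G$ is the symbol of $G$, then a multiplication of $2\times2$ matrices on the range of $\Pi_1$ shows that
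\begin{equation}\label{prin}
\mathsf G(\LL+\mathsf B)=(\LL+\mathsf A)\mathsf G.
\end{equation}

Let $G_1(Z)$ and $\mathcal A_1(Z)$ be the parts of $G$ and $\mathcal A$ that are linear in $Z$, obtained by replacing $\gamma$ with $n/2$. Let $G_2:=G-1-G_1(Z)$. We define the symbol $r$ by
\begin{equation*}
\BB_r(Z):=G_1(\LL Z)+[G_1(Z),\LL]+\BB_b(Z)-\mathcal A_1(Z).
\end{equation*}
The terms of order $1$ cancel, by the linear part of \eqref{prin}, so $r\in\mathcal M^0$. Moreover
\begin{equation*}
\begin{split}
\partial_sG&+G(\LL+\BB_b(Z))-(\LL+\mathcal A+\BB_r(Z))G=\partial_sG-G_1(\LL Z)-\BB_r(Z)(G-1)\\
&+\big\{[G_2,\LL]+(G-1)\BB_b(Z)-(\mathcal A-\mathcal A_1(Z))-\mathcal A(G-1)\big\}.
\end{split}
\end{equation*}
By \eqref{maineq} and \eqref{small}, $\partial_sG-G_1(\LL Z)$ and $\BB_r(Z)(G-1)$ are errors. The operators in braces have order $1$ and size $\la\eps_1^2$. Their principal symbols add up to the nonlinear part of \eqref{prin}, which vanishes. So the right-hand side is an error, and $W_1:=GW$ solves
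\begin{equation}\label{W1}
\partial_sW_1=(\LL+\mathcal A+\BB_r(Z))W_1+\mathcal E_1W,\qquad\|\mathcal E_1\|\la\eps_1^2.
\end{equation}

Let $r_{22}:=\Pi_2(\xi+\eta)\,r\,\Pi_2(\xi)$ be the block that maps light waves to light waves. Since $G_1\Pi_2=\mathcal A_1\Pi_2=0$, it comes only from $\BB_b(Z)$. If $W=\Pi_2W$ in \eqref{2Q}, then $n'=0$ and $v'$ is one derivative smoother than $W$. Also, $\Pi_2\nabla=0$ and $\Pi_2P_1^{1/2}=\Pi_2$. Therefore
\begin{equation}\label{gain}
\chi_\lambda(\eta)\psi(\xi/\rho)\,r_{22}\in\mathcal M^{-1}.
\end{equation}

\medskip
\textbf{Step 2: the normal form.} We decompose $\chi_\lambda(\eta)r=m+m'+m''$, where
\begin{equation*}
\begin{split}
m&:=\chi_\lambda(\eta)\big[(1-\psi(\xi/\rho))\,r+(\psi(\xi/\rho)-\psi(\eps\xi))\,r_{22}\big],\\
m'&:=\chi_\lambda(\eta)\psi(\xi/\rho)(r-r_{22}),\qquad\qquad m'':=\chi_\lambda(\eta)\psi(\eps\xi)\,r_{22}.
\end{split}
\end{equation*}
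The symbol $m$ is admissible, and it is the symbol in the statement of the lemma. The operator $\BB_{m''}(Z)$ is an error by \eqref{gain}, and $\BB_r(Z-PZ)$ is an error by \eqref{small}.

It remains to remove $m'$. Its blocks $m'_{\sigma\sigma'}=\Pi_\sigma(\xi+\eta)\,m'\,\Pi_{\sigma'}(\xi)$ vanish unless $\sigma$ or $\sigma'$ has type $1$. With $\mathcal D_{\sigma\sigma'}$ as in Lemma \ref{nonres}, let
\begin{equation*}
y[z]:=-\sum_{\sigma,\sigma'}m'_{\sigma\sigma'}[\mathcal D_{\sigma\sigma'}^{-1}z],\qquad\mathcal C(Z):=\BB_y(Z).
\end{equation*}
Then $y\in\mathcal M^0$, and a comparison of symbols gives
\begin{equation}\label{homol}
\mathcal C(\LL Z)+[\mathcal C(Z),\LL]=-\BB_{m'}(Z).
\end{equation}
By Lemma \ref{nonres}, the blocks of $y$ with $\sigma\neq\sigma'$ belong to $\mathcal M^{-1}$. Modulo terms of order $-1$, the symbol of $\mathcal C(Z)$ is thus a linear combination of the rank one projections $\Pi_{(1,+)}(\xi)$ and $\Pi_{(1,-)}(\xi)$. The same is true of $\mathsf A$. These principal symbols commute, so $[\mathcal C(Z),\mathcal A]$ is an error. The operators $\mathcal C(Q(Z,Z))$, $\mathcal C(Z)\BB_r(Z)$ and $\BB_m(Z)\mathcal C(Z)$ are errors as well. By \eqref{W1} and \eqref{homol}, $W_2:=(1+\mathcal C(Z))W_1$ satisfies
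\begin{equation}\label{W2}
\partial_sW_2=(\LL+\mathcal A+\BB_m(Z))W_2+\mathcal E_2W,\qquad\|\mathcal E_2\|\la\eps_1^2,
\end{equation}
and
\begin{equation}\label{close}
\|W_2-W\|\la\eps_1\|W\|.
\end{equation}

\medskip
\textbf{Step 3: conclusion.} Let $\Pi_*:=\mathbf 1_{\{|\xi|\geq3\rho\}}\Pi_1$, which commutes with $\LL$. By construction,
\begin{equation*}
\mathcal A=\Pi_*\mathcal A\Pi_*,\qquad\Pi_*\BB_m(Z)=\BB_m(Z)\Pi_*=0.
\end{equation*}
So \eqref{W2} splits into two equations, coupled only through $\mathcal E_2$. Let $M:=\sup_{[0,t]}\|W\|$. Since $\LL+\mathcal A$ is skew-adjoint,
\begin{equation}\label{high}
\|\Pi_*W_2(s)\|-\|\Pi_*W_2(0)\|\la\eps_1^2TM.
\end{equation}
The function $u:=e^{-s\LL}(1-\Pi_*)W_2$ solves
\begin{equation*}
\partial_su=e^{-s\LL}\BB_m(Z)e^{s\LL}u+e^{-s\LL}(1-\Pi_*)\mathcal E_2W.
\end{equation*}
Let $[u]$ be its H\"older seminorm of exponent $1/2$ on $[0,t]$, which is finite. By Lemma \ref{Young} and the hypothesis on $X_I^m(Z)$,
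\begin{equation*}
[u]\la\eps_1M+\eps_1T^{1/2}[u]+\eps_1^2T^{1/2}M.
\end{equation*}
In view of \eqref{param}, this gives $[u]\la\eps_1M$. Combining it with \eqref{high} and \eqref{close}, we find $M-\|W(0)\|\la\eps^{2\delta/5}M$. This proves the first bound in \eqref{lin}.

For $|s-s'|\geq1$, the second bound follows from $[u]\la\eps_1M$, \eqref{close}, and $P_*\Pi_*=0$. For $|s-s'|\leq1$ it follows directly from \eqref{lineq}, because $\|P_*\BB_b(Z)\|\la\eps_1$.

\section{Proof of Proposition \ref{Prob}}\label{ProbProof}

\subsection{The derivative of the solution map}

We use the variance norm $\mathbf s$ defined in \eqref{sdef}. By a \emph{test quantity} on $[0,t]$ we mean one of the following linear functions of $Z$:
\begin{equation}\label{tests}
PZ(s,x),\quad s\in[0,t],\ x\in\T;\qquad\qquad|I|^{-1/2}X_I^m(Z),\quad I\subseteq[0,t],\ m\in\mathcal F.
\end{equation}
Each of them is a matrix whose dimensions are bounded by a fixed power of $1/\eps$, and $\|Z\|_{S_t}$ is the supremum of their norms.

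\begin{lemma}\label{deriv}
If $\mathcal S_t(g)<1$ and $F$ is a test quantity on $[0,t]$, then $\mathbf s(D_gF)\la\eps$. The same bound holds for every $g$ if $Z$ is replaced by $e^{s\LL}Z(0)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{deriv}]
For $g'\in\mathcal H$, the function $D_gZ\,g'$ solves the linearized equation with data $\eps\mathfrak a(D)g'$. Let $\mathcal U(s):=P_*e^{-s\LL}D_gZ(s)$, an operator from $\mathcal H$ to $P_*L^2$. By Proposition \ref{Det} (ii),
\begin{equation}\label{Us}
\|\mathcal U(s)\|\lesssim\eps,\qquad\|\mathcal U(s)-\mathcal U(s')\|\la\eps\eps_1|s-s'|^{1/2}.
\end{equation}
For $F=PZ(s,x)$, which has six components, the claim follows from the first bound and Bernstein's inequality.

For the other test quantities, define
\begin{equation*}
\mathcal X(s)(Y):=e^{-s\LL}\BB_m(e^{s\LL}Y)e^{s\LL},\qquad Y\in P_*L^2.
\end{equation*}
Then $D_gX_I^m(Z)=\int_I\mathcal X(s)\circ\mathcal U(s)\,ds$. By Lemma \ref{variance}, $\mathbf s(\mathcal X(s))\la1$ and $\mathbf s(\int_I\mathcal X)\la|I|^{1/2}$. We apply Lemma \ref{Young}, regarding $\mathcal X(s)$ as the linear map $\mathcal U\mapsto\mathcal X(s)\circ\mathcal U$, with the operator norm on its domain and the norm $\mathbf s$ on its range. By \eqref{sprop}, \eqref{Us} and \eqref{param},
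\begin{equation*}
\mathbf s(D_gX_I^m(Z))\la\eps|I|^{1/2}+\eps\eps_1|I|\lesssim\eps|I|^{1/2}.
\end{equation*}
For the linear solution, $\mathcal U(s)=\eps\mathfrak a(D)$ is constant and the same proof applies.
\end{proof}

We can now prove part (i). The set $\mathcal G_t:=\{\mathcal S_t<1\}$ is open, and $\mathcal S_t$ is continuous on it, by the local theory. Suppose that $g_j\in\mathcal G_t$ converge to $g$. The bounds of Proposition \ref{Det} (i) pass to the limit on compact subintervals of the interval of existence. So the solution with parameter $g$ exists on $[0,t]$, and $\mathcal S_t(g_j)\to\mathcal S_t(g)$. Hence $\mathcal S_t$ is continuous on $\mathcal H$. By Lemma \ref{deriv}, \eqref{sprop}, and the bound $1/R\lesssim\eps^3$, it is locally Lipschitz on $\mathcal G_t$ with constant $\la\eps/\eps_1$. It is constant outside $\mathcal G_t$, and part (i) follows.

\subsection{The bootstrap}

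Call a test quantity \emph{discrete} if $s$ and the endpoints of $I$ are grid times, and $x$ belongs to the net. Let $t$ be a grid time, and let $Y$ be either the linear solution with $\|g\|\leq R$, or the nonlinear solution with $\mathcal S_t<1$. In both cases $|\nabla_{s,x}PY|+\|\BB_m(Y)\|\la\eps L^{3/2}$. Since $h\approx\eps^{4K}$, rounding $(s,x)$ to the grid and rounding $I$ inwards shows that
\begin{equation}\label{round}
\|Y\|_{S_t}\leq\eps_1/8+\max\{\|F\|:F\text{ is a discrete test quantity of }Y\text{ on }[0,t]\}.
\end{equation}

We have $\|g\|\leq R/4$ with overwhelming probability. For the linear solution each test quantity is linear in $g$. By \eqref{Khin} and Lemma \ref{deriv}, $(\E\|F\|^p)^{1/p}\la_p\eps$ for every $p$. Markov's inequality with large $p$, a union bound, and \eqref{round} give $\|e^{s\LL}Z(0)\|_{S_T}\leq\eps_1/4$ with overwhelming probability. In particular $\mathcal S_0\leq1/4$ with overwhelming probability.

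\begin{lemma}\label{gap}
For every $M$ and every grid time $t$,
\begin{equation*}
\mathbb P(1/4<\mathcal S_t\leq1/2)\lesssim_M\eps^M.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{gap}]
Let $\Theta:=\theta(\mathcal S_t)$, and let $F$ be a test quantity on $[0,t]$. We extend $\Theta F$ by zero outside $\mathcal G_t$. This gives a Lipschitz function on $\mathcal H$.

We claim first that $\E[\Theta F]=0$. The equation \eqref{maineq} is invariant under translations and under the reflection $Z(x)\mapsto-Z(-x)$. The law of $g$ is invariant under the same transformations, and they commute with $\mathfrak a(D)$ because $\nn_1,\nn_2$ are even. A translation conjugates $X_I^m(Z)$ by a unitary operator. The reflection does the same, up to a sign, after replacing $m(\eta,\xi)$ by $m(-\eta,-\xi)$. So $\Theta$ is invariant too. Therefore $\E[\Theta Z(s,x)]$ is both independent of $x$ and odd in $x$, and it vanishes. The claim follows since $F$ is linear in $Z$.

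Let $g'$ be an independent copy of $g$. Almost everywhere,
\begin{equation*}
D_g(\Theta F)g'=\Theta\,(D_gF)g'+(\nabla_g\Theta\cdot g')F.
\end{equation*}
For fixed $g$, the first term is a Gaussian matrix. By \eqref{Khin} and Lemma \ref{deriv}, its $L^p$ norm in $g'$ is $\la_p\eps$. The second term is a scalar Gaussian times a fixed matrix. It vanishes unless $\mathcal S_t(g)<1$, and then $\|F\|\,|\nabla_g\Theta|\la\eps_1\cdot\eps/\eps_1=\eps$. Pisier's inequality \eqref{Pisier} now gives
\begin{equation*}
(\E\|\Theta F\|^p)^{1/p}\la_p\eps.
\end{equation*}
Thus $\mathbb P(\|\Theta F\|\geq\eps_1/8)\lesssim_p\eps^{p\delta/20}$.

If $1/4<\mathcal S_t\leq1/2$ and $\|g\|\leq R/4$, then $\Theta=1$ and $\|Z\|_{S_t}>\eps_1/4$. By \eqref{round}, some discrete test quantity has norm at least $\eps_1/8$. The lemma follows from a union bound, with $p$ large.
\end{proof}

Finally, if $\mathcal S_t\leq1/4$ and $t+h\leq T$, then $\mathcal S_{t+h}\leq1/2$. Indeed, as long as $\mathcal S_{t'}<1$, Proposition \ref{Det} (i) allows us to continue the solution, and gives $|\partial_sPZ|+\|\BB_m(Z)\|\la\eps_1$. Hence $\mathcal S_{t'}-\mathcal S_t\la h^{1/2}$ for $t'\in[t,t+h]$, and the claim follows by continuity.

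Suppose now that $\mathcal S_0\leq1/4<\mathcal S_T$. At the first grid time with $\mathcal S_t>1/4$ we have $\mathcal S_t\leq1/2$. By Lemma \ref{gap} and a union bound over the grid, this has probability $\lesssim_M\eps^M$ for every $M$. This completes the proof of Proposition \ref{Prob}.

\section{Technical estimates}\label{technical}

\subsection{Linear and bilinear estimates}

For a matrix symbol $p(x,\xi)$, periodic in $x$, let $\Op(p)$ denote the standard quantization, and let
\begin{equation*}
|p|_r:=\max_{|a|,|b|\leq k_*}\ \sup_{x,\xi}\,\langle\xi\rangle^{|b|-r}|\partial_x^a\partial_\xi^bp(x,\xi)|.
\end{equation*}

\begin{lemma}\label{calculus}
There are absolute integers $k_*$ and $k_0$ such that the following hold, uniformly in $L\geq1$.

(i) $\|\Op(p)\|\lesssim|p|_0$. If $r,r'\in\{-1,0,1\}$ and $r+r'\leq1$, then
\begin{equation*}
\|\Op(p)\Op(p')-\Op(pp')\|\lesssim|p|_r|p'|_{r'}.
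\end{equation*}

(ii) If $m\in\mathcal M^r$, $r\in\{-1,0,1\}$, then $\BB_m(Y)=\Op(p)$ with $|p|_r\la\|Y\|_{W^{k_0,\infty}}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{calculus}]
On $\R^3$, part (i) follows from the $L^2$ boundedness and composition theorems for the classes $S^r_{1,0}$, see \cite[Section 18.1]{Ho}. To pass to $\T$, apply these bounds to a periodic function times a cutoff at scale $\ell$, and let $\ell\to\infty$.

For (ii), $p(\cdot,\xi)$ is the Fourier multiplier $m(\cdot,\xi)$ applied to $Y$. If $k_0$ is a large even integer, the multipliers $\eta^a\langle\eta\rangle^{-k_0}\partial_\xi^bm(\eta,\xi)$ have kernels with $L^1$ norm $\la\langle\xi\rangle^{r-|b|}$.
\end{proof}

The next lemma is Young's argument \cite{Yo} at the endpoint exponent $1/2$. The logarithm is finite because the estimate is trivial on intervals of length less than one.

\begin{lemma}\label{Young}
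Let $\mathcal X(s)$, $s\in[0,t]$, be a continuous family of linear maps between two Banach spaces, and let $u$ take values in the first space. Assume that, for all $s,s'$ and all $I\subseteq[0,t]$,
\begin{equation*}
\|\mathcal X(s)\|\leq A_1,\qquad\Big\|\int_I\mathcal X(s)\,ds\Big\|\leq A_1|I|^{1/2},\qquad\|u(s)-u(s')\|\leq A_2|s-s'|^{1/2}.
\end{equation*}
Then
\begin{equation*}
\Big\|\int_I\mathcal X(s)u(s)\,ds\Big\|\leq A_1|I|^{1/2}\sup\|u\|+CA_1A_2|I|\log(2+t).
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Young}]
Divide $I$ into $2^j$ equal intervals. Let $\Sigma_j$ be the integral obtained by freezing $u$ at the left endpoint of each of them. Then $\|\Sigma_0\|\leq A_1|I|^{1/2}\sup\|u\|$. The difference $\Sigma_{j+1}-\Sigma_j$ is a sum of $2^j$ terms of norm at most $A_1A_22^{-j-1}|I|$. Once $2^{-j}|I|\leq1$, the sum $\Sigma_j$ differs from the integral by at most $A_1A_2|I|$.
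\end{proof}

Let $X$ be a linear map from a finite dimensional real Hilbert space, with orthonormal basis $(Y_j)$, to the complex $d_1\times d_2$ matrices. We define
\begin{equation}\label{sdef}
\mathbf s(X)^2:=\max\Big\{\sup_{\|w\|=1}\sum_j\|X(Y_j)w\|^2,\ \sup_{\|w\|=1}\sum_j\|X(Y_j)^*w\|^2\Big\}.
\end{equation}
The two sums are squares of Hilbert--Schmidt norms. So $\mathbf s$ is a norm, it does not depend on the basis, and
\begin{equation}\label{sprop}
\|X(Y)\|\leq\mathbf s(X)\|Y\|,\qquad\mathbf s(X\circ\mathcal U)\leq\mathbf s(X)\|\mathcal U\|
\end{equation}
for any linear map $\mathcal U$ between real Hilbert spaces.

We use two known inequalities. Let $g,g'$ be independent standard Gaussian vectors, and let $p\geq1$. Pisier's inequality \cite[Theorem 2.2]{Pi} states that a Lipschitz function $F$ with values in a finite dimensional normed space satisfies
\begin{equation}\label{Pisier}
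\E\|F(g)-\E F(g)\|^p\leq(\pi/2)^p\,\E\|DF(g)g'\|^p.
\end{equation}
The tail bound $\mathbb P(\|X(g)\|\geq y)\leq(d_1+d_2)e^{-y^2/2\mathbf s(X)^2}$, see \cite[Theorem 1.5]{Tr}, gives the noncommutative Khintchine inequality
\begin{equation}\label{Khin}
(\E\|X(g)\|^p)^{1/p}\lesssim(p+\log(d_1+d_2))^{1/2}\,\mathbf s(X).
\end{equation}

\subsection{Analysis of the phase functions}

We consider the phases
\begin{equation}\label{phases}
\Phi(\xi,\eta)=\pm\Lambda_i(\xi)\pm\Lambda_j(\xi-\eta)\pm\Lambda_l(\eta),\qquad i,j,l\in\{1,2\}.
\end{equation}
The first lemma counts resonances, uniformly in the frequency $\xi$.

\begin{lemma}\label{count}
For any phase \eqref{phases}, any $\xi\in\R^3$, and any $\tau\in(0,T]$,
\begin{equation*}
L^{-3}\sum_{\eta\in\mathbb Z_L^3,\,|\eta|\leq2\lambda}\frac{\tau^2}{(1+\tau|\Phi(\xi,\eta)|)^2}\lesssim\lambda^3\tau.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{count}]
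The phase is Lipschitz in $\eta$, and $\tau\leq L$. So the summand changes by a bounded factor on each cell of the lattice, and we may replace the sum by an integral over $|\eta|\leq3\lambda$. It then suffices to prove that
\begin{equation}\label{sublevel}
\big|\{\eta:\ |\eta|\leq3\lambda,\ |\Phi(\xi,\eta)|\leq y\}\big|\lesssim\lambda^3y\qquad\text{ for all }y>0.
\end{equation}
We may assume $y\leq1/4$. Let $c_0>0$ be a small constant.

If $|\xi|\geq c_0$, we use the variables $r=|\eta|$ and $r'=|\xi-\eta|$. After integration in the angle around $\xi$, the volume element is
\begin{equation*}
2\pi|\xi|^{-1}rr'\,dr\,dr'=2\pi c_j^{-2}|\xi|^{-1}r\,dr\,\Lambda_j\,d\Lambda_j,\qquad\Lambda_j=\Lambda_j(\xi-\eta)\lesssim|\xi|+\lambda.
\end{equation*}
For fixed $r$, the variable $\Lambda_j$ lies in an interval of length $2y$. This gives \eqref{sublevel}.

If $|\xi|\leq c_0$, then $\Phi=\pm1\pm\Lambda_j(\eta)\pm\Lambda_l(\eta)+O(c_0)$. We have $|\Phi|\geq1/2$ unless $j\neq l$ and the last two signs are opposite. In that case $|\Phi|\leq1/4$ forces $\Lambda_2(\eta)-\Lambda_1(\eta)\in[1/2,3/2]$, which confines $\eta$ to a fixed annulus. The radial derivative of $\Lambda_2-\Lambda_1$ is bounded below on this annulus. If $c_0$ is small, so is the absolute value of the radial derivative of $\Phi$, and \eqref{sublevel} follows.
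\end{proof}

\begin{lemma}\label{variance}
Let $m$ be admissible, and let $\mathcal X(s)(Y)=e^{-s\LL}\BB_m(e^{s\LL}Y)e^{s\LL}$ for real $Y\in P_*L^2$. Then $\mathbf s(\mathcal X(s))\la1$, and $\mathbf s(\int_I\mathcal X(s)\,ds)\la|I|^{1/2}$ for all $I\subseteq[0,T]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{variance}]
Since $\mathcal X(s)$ extends complex linearly in $Y$, we may compute \eqref{sdef} in a complex orthonormal basis. We take $Y=L^{-3/2}e^{i\eta\cdot x}z$, where $|\eta|\leq2\lambda$ and $z$ is a unit eigenvector of $\LL(\eta)$, with eigenvalue $-i\omega_{\sigma''}(\eta)$. Then $\int_I\mathcal X(s)(Y)\,ds$ shifts frequencies from $\xi$ to $\xi+\eta$ and multiplies by the matrix
\begin{equation*}
L^{-3/2}\sum_{\sigma,\sigma'}\Pi_\sigma(\xi+\eta)\,m(\eta,\xi)[z]\,\Pi_{\sigma'}(\xi)\int_Ie^{is[\omega_\sigma(\xi+\eta)-\omega_{\sigma'}(\xi)-\omega_{\sigma''}(\eta)]}\,ds.
\end{equation*}
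The time integral is $\lesssim|I|/(1+|I||\Phi|)$, where $\Phi$ is the expression in brackets, and $|m|\la1$. For the first sum in \eqref{sdef}, we use Plancherel's theorem and sum the squares over $\eta$ with $\xi$ fixed. For the second, we sum with $\xi+\eta$ fixed. In both cases $\Phi$ has the form \eqref{phases}, after changing $\eta$ to $-\eta$ if necessary, and Lemma \ref{count} gives the bound $\la|I|$. The bound on $\mathcal X(s)$ is the same computation without the time integral.
\end{proof}

The next lemma shows that high frequency Langmuir waves are not resonant.

\begin{lemma}\label{nonres}
There is a constant $C_0\geq10$ with the following property. Assume that $|\eta|\leq2\lambda$, $|\xi|\geq C_0\lambda$, and that $\sigma$ or $\sigma'$ has type $1$. Then the matrix
\begin{equation*}
\mathcal D_{\sigma\sigma'}(\eta,\xi):=\LL(\eta)+i\big(\omega_\sigma(\xi+\eta)-\omega_{\sigma'}(\xi)\big)
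\end{equation*}
is invertible. In this region its inverse satisfies the bounds of $\mathcal M^0$ if $\sigma=\sigma'$, and the bounds of $\mathcal M^{-1}$ if $\sigma\neq\sigma'$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{nonres}]
The matrix is normal, and $\LL(\eta)$ has eigenvalues $\pm i\Lambda_l(\eta)$, $l=1,2$.

If $\sigma=\sigma'$, then $|\Lambda_1(\xi+\eta)-\Lambda_1(\xi)|\leq c_1|\eta|$, while $\Lambda_l(\eta)\geq(1+c_1^2|\eta|^2)^{1/2}$ because $c_1<c_2$. So $\|\mathcal D_{\sigma\sigma}^{-1}\|\lesssim\langle\eta\rangle$. Also $\mathcal D_{\sigma\sigma}$ satisfies the bounds of $\mathcal M^0$.

If $\sigma\neq\sigma'$, then $|\omega_\sigma(\xi+\eta)-\omega_{\sigma'}(\xi)|\geq\min(2c_1,c_2-c_1)|\xi|-C\lambda$, and $\|\LL(\eta)\|\lesssim\lambda$. For $C_0$ large, $\|\mathcal D_{\sigma\sigma'}^{-1}\|\lesssim|\xi|^{-1}$. Also $\mathcal D_{\sigma\sigma'}$ satisfies the bounds of $\mathcal M^1$.

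In both cases the bounds on the derivatives follow by differentiating the inverse.
\end{proof}

The last lemma identifies the limit of the sums in the proof of Theorem \ref{MainThm2}.

\begin{lemma}\label{manifold}
Let $\Omega(k',k''):=\Lambda_i(k'+k'')-\Lambda_j(k')-\Lambda_l(k'')$. Then $\nabla\Omega\neq0$ on $\{\Omega=0\}$. Moreover, let $F$ be a bounded, compactly supported function on $\R^6$, continuous where $k'$, $k''$ and $k'+k''$ are nonzero. Then, as $t\to\infty$ and $t/L\to0$,
\begin{equation*}
\Big(\frac{2\pi}{L}\Big)^6\sum_{k',k''\in\mathbb Z_L^3}F\,\frac{1-\cos(t\Omega)}{t\Omega^2}\longrightarrow\pi\iint F\,\boldsymbol\delta(\Omega)\,dk'dk''.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{manifold}]
If $\nabla\Omega=0$, the three waves have the same group velocity $w$. A wave of type $j$ with group velocity $w$ has $\Lambda_j=(1-|w|^2/c_j^2)^{-1/2}$ and frequency $\Lambda_jw/c_j^2$. If also $\Omega=0$, then $\Lambda_i$ is strictly larger than the other two terms. This forces $w\neq0$, $i=1$ and $j=l=2$. The relation between the three frequencies then reads
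\begin{equation*}
\Lambda_1(k'+k'')/c_1^2=(\Lambda_2(k')+\Lambda_2(k''))/c_2^2=\Lambda_1(k'+k'')/c_2^2,
\end{equation*}
which is impossible.

Let $\mathsf k(y):=(1-\cos y)/y^2$. Then $\mathsf k\geq0$, $\int\mathsf k=\pi$, and $|\mathsf k(y)|+|\mathsf k'(y)|\lesssim(1+y^2)^{-1}$. The kernel in the sum is $t\,\mathsf k(t\Omega)$. If $F$ is continuous, replacing the sum by an integral costs $o(1)+O(t/L)$, and the integral converges to the stated limit by the coarea formula. So the positive measures defined by the sums converge vaguely. The convergence extends to the stated class of functions, because their discontinuities lie in three subspaces of dimension $3$, which are null sets for the limiting measure.
\end{proof}

\end{document}
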